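\documentclass[12pt,twoside]{amsart}

\usepackage{amssymb}
\usepackage{times,a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Z}{{\mathcal Z}}
\newcommand{\Pn}{{\mathcal P_n}}
\newcommand{\W}{{\mathbf W}}
\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\codim}{\operatorname{codim}}

\title{Rigidity and tolerance for the zeroes of an arbitrary Gaussian entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
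\begin{abstract}
We determine, up to mutual absolute continuity, the conditional law of the zeroes of a Gaussian entire function in a bounded set given its zeroes outside that set. No symmetry, growth or regularity of the covariance is assumed. The conditional law is equivalent to a Hausdorff measure on a real algebraic set, which is described by the rational functions that act almost isometrically on the associated reproducing kernel Hilbert space. For a Fock space with an arbitrary weight, two configurations are interchangeable exactly when the difference of their potentials is square integrable at infinity for the Bergman measure. For the zero sets that imitate a doubling measure $\mu$, the rigid statistics are the power sums of those orders $k$ for which $\int(1+|z|)^{-2k}d\mu=\infty$. We also prove that the laws of the zero sets of any two Gaussian entire functions are either equivalent or mutually singular, and say which. Theorems of Ghosh and Peres and of Gangopadhyay, Ghosh and Tan treated one family of rotation invariant Taylor series.
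\end{abstract}
\maketitle

\section{Introduction}

The question studied here is how much the zeroes of a random entire function outside a bounded set reveal about its zeroes inside that set. For a Poisson point process, whatever its intensity, the outside reveals nothing. Buckley, Massaneda and Ortega-Cerd\`a \cite{BMO} showed that every doubling measure on the plane can also be imitated by the zero set of a Gaussian entire function. They found that these sets are much more `rigid' than the Poisson process, in the sense that they fluctuate less and have fewer holes.

At about the same time Ghosh and Peres \cite{GP} discovered an exact form of rigidity. For $\sum a_jz^j/\sqrt{j!}$, which is the case of Lebesgue measure, the outside zeroes determine the number and the sum of the inside zeroes. They also proved \emph{tolerance}: subject to these two constraints, the conditional law is equivalent to Lebesgue measure. Ghosh and Krishnapur \cite{GK} began a systematic study of the possible degrees of rigidity, and showed that for $\sum a_jz^j/(j!)^{\alpha/2}$ the power sums of order at most $1/\alpha$ are rigid. The matching tolerance is due to Gangopadhyay, Ghosh and Tan \cite{GGT}. Kiro and Nishry \cite{KN} obtained rigidity for Taylor series with Hayman admissible covariance. To our knowledge tolerance was known only for the family of \cite{GK}, and the rigid statistics had not been identified for the non-radial processes of \cite{BMO}.

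We solve the problem for every Gaussian entire function. By this we mean a series $f=\sum a_jg_j$, where the $a_j$ are independent standard complex Gaussians and the $g_j$ are entire functions with $\sum|g_j|^2$ locally bounded. Let $H$ be the Hilbert space whose reproducing kernel is the covariance $K(z,w)=\E[f(z)\overline{f(w)}]$. Deterministic zeroes can be divided out, so we assume that $K(z,z)>0$ everywhere.

Fix a bounded Borel set $U\subset\C$. We write $\Z(f)$ for the zeroes of $f$, counted with multiplicity, and encode those in $U$ by the monic polynomial
\[
P(z)=\prod_{\lambda\in\Z(f)\cap U}(z-\lambda),\qquad n=\deg P.
\]
A random object is \emph{rigid} if it is almost surely equal to a measurable function of $\Z(f)\setminus U$. The \emph{conditional law} always means the law of the zeroes in $U$ given $\Z(f)\setminus U$.

Let $\Pn$ be the space of polynomials of degree at most $n$. For a non-zero subspace $W\subset\Pn$ put
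\[
H^W=\{u\text{ entire}:Qu\in H\text{ for all }Q\in W\}.
\]
This is a Hilbert space under the norm $(\sum_i\|Q_iu\|^2)^{1/2}$, where $(Q_i)$ is a basis of $W$. A Hermitian form is called Hilbert--Schmidt if the operator representing it is. This property is unchanged by passing to an equivalent norm, or to a closed subspace of finite codimension.

\begin{thm}\label{main}
Let $f$ be any Gaussian entire function and $U$ any bounded Borel set. Then $n$ is rigid, and there is a rigid subspace $W\subset\Pn$ such that, almost surely, $P\in W$, the space $PH^W$ has finite codimension in $H$, and the following hold.

\noindent (a) The real algebraic set
\[
V=\{Q\in W:\ u\mapsto\|Qu\|^2-\|Pu\|^2\text{ is a Hilbert--Schmidt form on }H^W\}
\]
is rigid up to dilation.

\noindent (b) The conditional law is equivalent to the image, under $Q\mapsto\Z(Q)$, of the Hausdorff measure of dimension $\dim V$ on
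\[
\{Q\in V:\ \deg Q=n,\ \Z(Q)\subset U,\ \codim QH^W=\codim PH^W\}.
\]
\end{thm}

The forms $u\mapsto\|Qu\|^2$, $Q\in W$, span a finite dimensional real vector space, in which the Hilbert--Schmidt forms make up a subspace. So $V$ is cut out by finitely many Hermitian quadrics. The outside zeroes therefore impose linear and Hermitian quadratic equations on the coefficients of $P$, and no equations of any other kind. The space $W$ is given explicitly in \eqref{defW} in terms of the following notions.

\begin{defn}
For a rational function $R$ let $H_R=\{v\in H:Rv\in H\}$. We denote by $\A$ the set of those $R$ for which $H_R$ has finite codimension in $H$. We call $R\in\A$ \emph{almost isometric} if $v\mapsto\|Rv\|^2-\|v\|^2$ is a Hilbert--Schmidt form on $H_R$.
\end{defn}

Most spaces met in practice have the \emph{division property}: if $v\in H$ and $v(\lambda)=0$ then $v/(z-\lambda)\in H$. In this case the linear equations disappear.

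\begin{cor}\label{division}
Suppose that $H$ is infinite dimensional and has the division property. Then $V=\{Q\in\Pn:Q/P\text{ is almost isometric}\}$, and the conditional law is equivalent to the image of the Hausdorff measure of dimension $\dim V$ on $\{Q\in V:\deg Q=n,\ \Z(Q)\subset U\}$.
\end{cor}

The measure class now depends on the outside only through a rigid function of the inside. This is strong tolerance in the sense of \cite{GK}. The Appendix contains an example without the division property in which $W\neq\Pn$.

For Fock spaces the criterion takes a potential theoretic form. Let $\nu$ be a locally finite measure on $\C$. Assume that the entire functions in $L^2(\nu)$ form an infinite dimensional closed subspace $\mathcal F^2_\nu$, on which point evaluations are locally uniformly bounded. The \emph{Bergman measure} is $d\sigma=K(z,z)\,d\nu$.

\begin{thm}\label{fock}
Let $H=\mathcal F^2_\nu$. The set of monic polynomials $Q$ of degree $n$ such that
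\[
\int_{|z|>r}\big(\log|Q|-\log|P|\big)^2\,d\sigma<\infty\qquad\text{for large }r
\]
is real algebraic and rigid. The conditional law is equivalent to the Hausdorff measure of top dimension on this set, restricted to those $Q$ with $\Z(Q)\subset U$.
\end{thm}

We return to the setting of \cite{BMO}. Let $\mu=\Delta\phi$ be a doubling measure, let $L>0$, and define $\rho_L$ by $L\mu(D(z,\rho_L(z)))=1$. Two Gaussian entire functions $g_L$ and $f_L$ are attached there to the Fock space with weight $e^{-2L\phi}\rho_L^{-2}dm$, where $m$ is Lebesgue measure. The first is built from an orthonormal basis and the second from a frame of reproducing kernels. Put
\[
\kappa=\min\Big\{k\in\mathbb N:\int_\C\frac{d\mu(z)}{(1+|z|)^{2k}}<\infty\Big\},
\]
which is finite because $\mu$ has polynomial growth. Write $p_k(Q)$ for the sum of the $k$-th powers of the zeroes of $Q$.

\begin{thm}\label{doubling}
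Let $f$ be $g_L$ or $f_L$, for any doubling measure $\mu$ and any $L$. Then $n$ and $p_1(P),\dots,p_{\kappa-1}(P)$ are rigid. The conditional law is equivalent to Lebesgue measure on the affine space of monic polynomials $Q$ of degree $n$ with $p_k(Q)=p_k(P)$ for $1\le k<\kappa$, restricted to those $Q$ with $\Z(Q)\subset U$.
\end{thm}

\begin{rems}
1. For Lebesgue measure $\kappa=2$, and we recover the theorem of Ghosh and Peres. For $\phi(z)=|z|^{2/\alpha}$ we get $\kappa=\lfloor1/\alpha\rfloor+1$, in agreement with the level found in \cite{GK,GGT}. Local irregularities of $\mu$ play no role.

\noindent 2. In general the answer need not be a list of complex power sums. In the Appendix we give examples where only their real parts are rigid, and others where the inside zeroes are determined up to reflections in a line and no further.

\noindent 3. We identify the conditional measure class. We do not give bounds for the density, such as those proved in \cite{GGT} for the family considered there.
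\end{rems}

Sodin \cite{Sod} observed, following Calabi, that two Gaussian analytic functions have equally distributed zeroes only if they agree in law up to a deterministic zero-free factor. Our last result is the corresponding statement for measure classes.

\begin{thm}\label{dichotomy}
Let $f_1$ and $f_2$ be Gaussian entire functions with spaces $H_1$ and $H_2$. The laws of $\Z(f_1)$ and $\Z(f_2)$ are either equivalent or mutually singular. They are equivalent if and only if there is a zero-free entire function $\omega$ such that $\omega H_1=H_2$ and $v\mapsto\|\omega v\|_{H_2}^2-\|v\|_{H_1}^2$ is a Hilbert--Schmidt form on $H_1$.
\end{thm}

The dichotomy is false in the unit disc, as $a_0+a_1z$ and $a_0+a_1z+a_2z^2$ show.

Earlier proofs of rigidity estimate the variance of linear statistics, and earlier proofs of tolerance approximate $f$ by polynomials. We do neither. We resample $f$ given its outside zeroes, and show that the new function is $f$ multiplied by an almost isometric rational function. Tolerance then comes from a Kac--Rice formula on a manifold of subspaces of $H$, together with the Feldman--H\'ajek theorem. Several ingredients have antecedents. Averages of $\log|f|$ over large circles were used to reconstruct $f$ from its zeroes by Peres and Vir\'ag \cite{PV}, see also \cite[Chapter 5]{HKPV}. For determinantal processes, the use of multiplication by rational functions to compare Palm measures is due to Bufetov \cite{Buf} and Bufetov and Qiu \cite{BQ}; see also Osada and Shirai \cite{OS}. The link between Palm measures and tolerance was studied by Ghosh \cite{Gho}. The trace estimate in the proof of Theorem~\ref{fock} is an elementary relative of the Berger--Shaw theorem \cite{BS}.

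Section~\ref{prelim} collects the probabilistic tools and the basic properties of $\A$, and Section~\ref{secdich} proves Theorem~\ref{dichotomy}. In Section~\ref{families} we define $W$ and study the manifolds in which it takes values. Theorem~\ref{main} and Corollary~\ref{division} are proved in Section~\ref{secmain}, and Theorems~\ref{fock} and \ref{doubling} in Section~\ref{secfock}.

We write $a\lesssim b$ if $a/b$ is bounded, and $a\simeq b$ if $b/a$ is bounded as well. For a non-zero polynomial $Q$, we let $H(Q)$ be the space of elements of $H$ that are divisible by $Q$. The sets and maps below are Borel or Souslin, and all measures are completed, so we do not comment further on measurability.

\section{Gaussian Measures and Rational Multipliers}\label{prelim}

\subsection{Technical Preliminaries}
Let $E$ be the Fr\'echet space of entire functions. A \emph{function space} is a Hilbert space continuously embedded in $E$, or in $q^{-1}E$ for some polynomial $q$. A finite sum of function spaces is a function space under the quotient norm. We shall often use the fact that the range of a bounded operator is closed if it has finite codimension.

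In each function space we fix an orthonormal basis $(e_j)$, obtained by applying the Gram--Schmidt process to a sequence of reproducing kernels. The coefficient functionals $\xi_j$ are then finite combinations of point evaluations. Hence $\xi_j(F)$ and the partial sums $\Pi_mF=\sum_{j\le m}\xi_j(F)e_j$ make sense for every $F$ in $E$ (or in $q^{-1}E$). For $H\subset E$ let $\gamma_H$ be the law of $\sum a_je_j$ on $E$. It does not depend on the basis, and it is the law of $f$. Under $\gamma_H$ the $\xi_j$ are independent standard Gaussians and $\Pi_mF\to F$ in $E$.

\begin{lemma}\label{gauss}
Let $H_1,H_2\subset E$ be function spaces.

\noindent (a) The measures $\gamma_{H_1}$ and $\gamma_{H_2}$ are equivalent or mutually singular. They are equivalent if and only if $H_1=H_2$ as sets and $\|\cdot\|_{H_1}^2-\|\cdot\|_{H_2}^2$ is a Hilbert--Schmidt form.

\noindent (b) If $H_1\subset H_2$ and $X\subset E$ is a Borel linear subspace with $\gamma_{H_2}(X)=1$, then $\gamma_{H_1}(X)=1$. In particular $H_2\subset X$.
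\end{lemma}
\begin{proof}
Part (a) is the Feldman--H\'ajek theorem \cite[Sections 2.7 and 6.4]{Bog}. For (b), rescale the norm of $H_1$ so that the inclusion is a contraction. The difference of the two kernels is then positive definite. So there are independent Gaussian functions $F_0,F_1$, with $F_1$ of law $\gamma_{H_1}$, such that $F_0+F_1$ and $F_0-F_1$ both have law $\gamma_{H_2}$. Both lie in $X$, and hence so does $F_1$. For the last claim take $H_1$ one dimensional.
\end{proof}

A typical $f$ does not belong to $H$, but it makes sense to ask whether it satisfies finitely many linear conditions. For a bounded linear map $\Lambda:H\to\C^k$ and $F\in E$ we write
\begin{equation}\label{series}
\Lambda F=\sum_j\xi_j(F)\Lambda e_j
\end{equation}
whenever the series converges. If $\Lambda$ depends holomorphically on a parameter then, for $\gamma_H$-almost every $F$, the series converges locally uniformly in the parameter (as in \cite[Lemma 2.2.3]{HKPV}).

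\begin{defn}
Let $H'\subset H$ be closed and of finite codimension. We say that $F\in E$ \emph{lies on} $H'$ if $\Lambda F=0$ for every bounded linear functional $\Lambda$ that vanishes on $H'$.
\end{defn}

If $F$ lies on $H'$ and on $H''$, then it lies on every closed subspace containing $H'\cap H''$. An element of $H$ lies on $H'$ exactly when it belongs to $H'$. If $\Pi_mF\to F$ in $E$, then $F$ lies on $H(Q)$ exactly when $Q$ divides $F$. Finally $\gamma_{H'}$-almost every $F$ lies on $H'$: the series converges by Lemma~\ref{gauss}(b), and the variances of its partial sums tend to zero.

\begin{lemma}\label{liouville}
Let $F$ be a random meromorphic function on $\C$ with $\sup_z\E\big|\log|F(z)|\big|<\infty$. Almost surely on the event that $F$ has finitely many zeroes and poles, $F$ is rational and $F(\infty)\neq0,\infty$.
\end{lemma}
\begin{proof}
By Fatou's lemma there is almost surely a sequence $r\to\infty$ along which the mean of $|\log|F||$ over $\{|z|=r\}$ stays bounded. Write $F=Re^h$, with $h$ entire and $R$ rational, $R(z)\sim cz^d$ at infinity. Then $\log|F|=d\log r+\re h+O(1)$ on these circles. Taking the mean gives $d=0$. The Fourier coefficients of $\re h$ on the circles are then bounded, so $h$ is constant.
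\end{proof}

We apply this to quotients of Gaussian entire functions, coupled in any manner. The hypothesis will hold because $f(z)/K(z,z)^{1/2}$ is a standard Gaussian for each $z$.

The next lemma is a form of the singularity half of Lemma~\ref{gauss}(a), in which the parameters may depend on the sample.

\begin{lemma}\label{test}
Let $H_1,H_2,Y\subset E$ be function spaces. For $i=1,2$ let $\mathcal T_i$ be a finite dimensional space of polynomials with $\mathcal T_iH_i\subset Y$, and regard its elements as operators from $H_i$ to $Y$. Let $S_i\in\mathcal T_i$ and $F_i\in E$ be random, with any joint law. Assume that the law of $F_i$ is absolutely continuous with respect to a mixture of measures $\gamma_{H'}$, where $H'\subset H_i$ is closed and of finite codimension. Then, almost surely on the event $S_1F_1=S_2F_2$, the operator $S_1S_1^*-S_2S_2^*$ is Hilbert--Schmidt on $Y$.
\end{lemma}
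\begin{proof}
Let $\Pi_m$ be the partial sum projections of $Y$. Let $A=\Pi_mA\Pi_m$ be self-adjoint with $\|A\|_\HS\le1$, and for $S,S'\in\mathcal T_i$ put
\[
\delta_i(A;S,S')=\langle A\Pi_m(SF_i),\Pi_m(S'F_i)\rangle-\tr(AS{S'}^*).
\]
Suppose first that $F_i$ has law $\gamma_{H'}$, and let $p$ be the orthogonal projection onto $H'$. The inner product has mean $\tr(p{S'}^*ASp)$ and variance $\|p{S'}^*ASp\|_\HS^2$. Hence
\[
\E|\delta_i(A;S,S')|^2\le(1+\codim H')^2\|S\|^2\|S'\|^2.
\]
For fixed $S,S'$ these variables therefore form a tight family, indexed by $m$ and $A$. Tightness persists under mixtures and under absolutely continuous changes of measure, so it holds for the given $F_i$. Expanding $S_i$ in a basis of $\mathcal T_i$, we see that the variables $\delta_i(A;S_i,S_i)$ also form a tight family.

Let $\mathcal D$ be the real span of the operators $SS^*$, $S\in\mathcal T_1$ or $S\in\mathcal T_2$. It is finite dimensional and contains $G=S_1S_1^*-S_2S_2^*$. Choose a Hilbert--Schmidt orthonormal basis $(A_l)$ of $\Pi_m\mathcal D\Pi_m$. It is deterministic and has at most $\dim\mathcal D$ elements. On the event $S_1F_1=S_2F_2$ we have
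\[
\|\Pi_mG\Pi_m\|_\HS^2=\sum_l|\tr(A_lG)|^2=\sum_l|\delta_1(A_l;S_1,S_1)-\delta_2(A_l;S_2,S_2)|^2.
\]
The right hand side is tight in $m$, and the left hand side increases to $\|G\|_\HS^2$. So the limit is almost surely finite.
\end{proof}

Let $\Theta$ be a complex manifold of dimension $s$. A \emph{holomorphic family of codimension $k$} is a family $(H_\theta)_{\theta\in\Theta}$ of subspaces of $H$ that is locally of the form $H_\theta=\ker\Lambda_\theta$, with $\Lambda_\theta:H\to\C^k$ surjective and holomorphic in $\theta$. We call $\theta$ a \emph{simple zero} of $F$ if $\Lambda_\theta F=0$ and the derivative of $\theta'\mapsto\Lambda_{\theta'}F$ at $\theta$ is injective. We need the following form of the Kac--Rice formula, in which $d\theta$ is any smooth volume form.

\begin{lemma}\label{kacrice}
Define a measure $\mathbf M$ on $\Theta\times E$ by
\[
\int G\,d\mathbf M=\E\sum_{\theta\text{ a simple zero of }f}G(\theta,f).
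\]
If $s\ne k$ then $\mathbf M=0$. If $s=k$ then $\mathbf M$ is equivalent to the restriction of $d\theta\,\gamma_{H_\theta}(dF)$ to the pairs for which $\theta$ is a simple zero of $F$.
\end{lemma}
\begin{proof}
The statement is local, and is trivial for $s>k$. Choose $k$ of the vectors $e_j$ so that $\Lambda_\theta$ is invertible on their span $N\cong\C^k$, and normalise $\Lambda_\theta$ to be the identity on $N$. Write $f=y+f'$, where $y\in N$ is a standard Gaussian vector and $f'$ is independent of $y$, with law $\gamma_{N^\perp}$. Then $\Lambda_\theta f=y-\Psi(\theta)$, where $\Psi(\theta)=-\Lambda_\theta f'$. If $s<k$, the image of $\Psi$ is a null set and there are no zeroes. If $s=k$, the area formula applied conditionally on $f'$ gives
\[
\int G\,d\mathbf M=\int\E\Big[G\big(\theta,f'+\Psi(\theta)\big)\,|\det\Psi'(\theta)|^2\,\pi^{-k}e^{-|\Psi(\theta)|^2}\Big]d\theta
\]
in local coordinates. Now $H_\theta$ is the graph of $-\Lambda_\theta$ over $N^\perp$. So $f'+\Psi(\theta)$ is the Gaussian function of $H_\theta$, for a norm whose square differs from the original one by a form of finite rank. Its law is equivalent to $\gamma_{H_\theta}$ by Lemma~\ref{gauss}(a).
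\end{proof}

We also recall two standard facts. If $T_\theta:H_0\to H$ is a holomorphic family of injective Fredholm operators, then the ranges form a holomorphic family and $T_\theta$ has, locally, a holomorphic left inverse. (Take a complement $N$ of one range and invert $(x,y)\mapsto T_\theta x+y$ on $H_0\oplus N$.) Secondly, a locally closed complex analytic set is a countable union of connected complex manifolds, which can be chosen so that finitely many given holomorphic maps, or holomorphic families of operators into $\C^r$, have constant rank on each.

\subsection{Rational multipliers}\label{multipliers}
Let $R\in\A$. Under the graph norm $H_R$ is a Hilbert space, so it is closed in $H$ and $R$ is bounded on it. Let $T_R$ be the operator on $H$ that is multiplication by $R$ on $H_R$ and zero on $H_R^\perp$. It is clear that $\A$ is an algebra. If $|t|>\|T_R\|$ then $T_R-t$ is invertible, so $(R-t)H_R$ has finite codimension in $H$. Thus
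\begin{equation}\label{unit}
R-t\text{ is a unit of }\A\text{ whenever }|t|>\|T_R\|.
\end{equation}
Although $\A$ may have uncountable dimension, it is controlled by countably many finite dimensional pieces.

\begin{lemma}\label{countable}
There is an increasing sequence of finite dimensional subspaces $B\subset\A$, containing the constants, with the following property. Any finitely many elements of $\A$ can be written as $N_i/M$, where the $N_i$ and $M$ belong to one of the spaces $B$ and $M$ is a unit of $\A$.
\end{lemma}
\begin{proof}
The open subsets $\{|R|>\|T_R\|\}$ of the Riemann sphere, $R\in\A$, cover the poles of all elements of $\A$. By Lindel\"of's theorem countably many of them do, say those given by $R_1,R_2,\dots$. Let $S$ be the set of poles of the $R_j$, and let $\A_0$ consist of the elements of $\A$ whose poles lie in $S$. This algebra has countable dimension, and we let the spaces $B$ exhaust it.

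If $\zeta\notin S$ is a pole of an element of $\A$, then $\|T_{R_j}\|<|R_j(\zeta)|<\infty$ for some $j$. By \eqref{unit}, $R_j-R_j(\zeta)$ is a unit of $\A$. It belongs to $\A_0$ and vanishes at $\zeta$. A finite product $M$ of such functions cancels all the poles outside $S$ of the given elements.
\end{proof}

For each such $B$, the function space $Y_B=BH$ contains $H$ as a closed subspace of finite codimension. Since $H_{1/M}=MH\cap H$, a non-zero $M\in B$ is a unit of $\A$ if and only if $M:H\to Y_B$ is Fredholm. So the units form an open subset $B^\times$ of $B$. Locally in $B^\times$ there are a holomorphic left inverse of $M$ and a holomorphic surjection $\Lambda_M:Y_B\to\C^r$ with kernel $MH$. For $N\in B$ we have
\begin{equation}\label{kernel}
H_{N/M}=\ker(\Lambda_MN).
\end{equation}

\section{Proof of Theorem~\ref{dichotomy}}\label{secdich}

If $\omega$ is as in the statement, then $\omega f_1$ and $f_2$ have equivalent laws by Lemma~\ref{gauss}(a), and so do the zero sets. It remains to find $\omega$ under the assumption that the laws of the zero sets are not mutually singular.

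In that case we may couple $f_1$ and $f_2$ so that the event $\Omega=\{\Z(f_1)=\Z(f_2)\}$ has positive probability. Let $(\tilde f_1,\tilde f_2)$ be an independent copy of the pair. Lemma~\ref{liouville} applies to $f_2\tilde f_1/(f_1\tilde f_2)$, and shows that this function is almost surely constant when $\Omega$ occurs for both pairs. By Fubini's theorem there is a deterministic zero-free entire function $\omega$ such that $f_2=c\,\omega f_1$ almost surely on $\Omega$, with $c\neq0$ a random constant. Replacing $f_1$ by $\omega f_1$, we may assume that $\omega=1$.

Let $Y=H_1+H_2$. If $Y$ is finite dimensional then $f_1\in H_2$ and $f_2\in H_1$ with positive probability. Hence $H_1=H_2$, and we are done. Otherwise let $\iota_i:H_i\to Y$ be the inclusions and put $C_i=\iota_i\iota_i^*$, so that $C_1+C_2=I$. By Lemma~\ref{test}, $|c|^2C_1-C_2$ is Hilbert--Schmidt almost surely on $\Omega$. This can hold for only one value of $|c|$, since $I$ is not Hilbert--Schmidt. Call this value $t$.

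Let $\eta$ be uniform on the unit circle and independent of the pair. Put $\eta'=\eta c/|c|$ on $\Omega$ and $\eta'=\eta$ elsewhere, so that $\eta'$ is also uniform and independent of the pair. Then $\eta f_2$ has the law of $f_2$, and $\eta'tf_1$ has the law of $tf_1$. They coincide on $\Omega$. So these two Gaussian laws are not mutually singular, and Lemma~\ref{gauss}(a) finishes the proof. \qed

\section{Holomorphic Families of Subspaces}\label{families}

Throughout this section $n$ is fixed and $P$ denotes an arbitrary non-zero element of $\Pn$. If $P\in W\subset\Pn$ and $(Q_i)$ is a basis of $W$, then
\begin{equation}\label{PHW}
PH^W=H(P)\cap\bigcap_iH_{Q_i/P}.
\end{equation}
We call $P$ \emph{regular} in $W$ if this space has finite codimension in $H$, that is, if $W\subset\A P$. Then $u\mapsto\|Pu\|$ is an equivalent norm on $H^W$. We call $W$ \emph{admissible} if it has a regular element. The quotient of two regular elements is a unit of $\A$. Therefore the space
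\[
W^\sharp=\A P\cap\Pn
\]
does not depend on the choice of a regular $P\in W$.

\begin{lemma}\label{strata}
The admissible subspaces of $\Pn$ are covered by countably many connected complex submanifolds $\Gamma$ of the Grassmannians of $\Pn$ with the following property. There are a Hilbert space $H_0$ and isomorphisms $J_W:H_0\to H^W$, $W\in\Gamma$, such that the operator $QJ_W:H_0\to H$ depends holomorphically on the pair $(W,Q)$, $Q\in W$.
\end{lemma}
\begin{proof}
Fix a space $B$ from Lemma~\ref{countable}, and integers $l$ and $d$. Consider the tuples $(Q_0,\dots,Q_l,N_0,\dots,N_l)\in\mathcal P_n^{l+1}\times B^{l+1}$ for which the $Q_i$ are linearly independent and
\[
\deg Q_0=d,\qquad N_0\in B^\times,\qquad Q_iN_0=Q_0N_i\quad(1\le i\le l).
\]
They form a locally closed analytic set. The span $W$ of the $Q_i$ is admissible, and by Lemma~\ref{countable} every admissible space arises in this way for some $B,l,d$. By \eqref{kernel} and \eqref{PHW}, $Q_0H^W$ is locally the kernel of the holomorphic family of finite rank operators
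\[
v\mapsto\big(v\bmod Q_0,\ \Lambda_{N_0}N_1v,\dots,\Lambda_{N_0}N_lv\big).
\]
Cover the set of tuples by countably many manifolds on which these operators, and the map to the Grassmannian, have constant rank. By the rank theorem the images are covered by countably many submanifolds $\Gamma$, each of which has a holomorphic lifting to the set of tuples. After subdividing $\Gamma$, we can find a holomorphic family of injective operators $I_W:H_0\to H$ with range $Q_0H^W$. Put $J_W=Q_0^{-1}I_W$. For $Q=\sum c_iQ_i$ we have $QJ_W=N_0^{-1}(\sum c_iN_i)I_W$, where $N_0^{-1}$ is the holomorphic left inverse of $N_0$. This is holomorphic in $(W,c)$.
\end{proof}

For each $\Gamma$ the set
\[
\Theta=\Theta(\Gamma)=\{(W,[P]):W\in\Gamma,\ P\text{ regular in }W\}
\]
is open in the projective bundle over $\Gamma$, because the Fredholm operators form an open set. The spaces $H_\theta=PH^W$, $\theta=(W,[P])$, form a holomorphic family of locally constant codimension $k(\theta)$. We fix countably many local defining maps $\Lambda_\theta$ covering all the manifolds $\Theta$, for all $n$.

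\begin{lemma}\label{carrier}
There is a Borel linear subspace $X\subset E$ with $\gamma_H(X)=1$ such that the following hold for every $F\in X$.

\noindent (a) $\Pi_mF\to F$ in $E$, and all the series $\Lambda_\theta F$ converge locally uniformly in $\theta$.

\noindent (b) If $R\in\A$ and $RF\in X$, then $F$ lies on $H_R$.
\end{lemma}
\begin{proof}
The conditions in (a) define a Borel linear subspace of full measure. For (b), cover the sets $B^\times$ by countably many open sets $O$ on which $\Lambda_M$ is defined. Fix $B$ and $O$, and let $\Pi_m'$ be the partial sum projections of $Y_B$. For $N\in B$, the series $(\Lambda_MN)f$ of \eqref{series} converges locally uniformly in $M\in O$ almost surely, and
\[
\E\big|\Lambda_M\Pi_m'(Nf)-(\Lambda_MN)f\big|^2=\|\Lambda_M(\Pi_m'-I)N\|_\HS^2\to0
\]
locally uniformly in $M$. Both terms on the left are holomorphic in $M$. So, along a deterministic subsequence of $m$, almost surely
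\begin{equation}\label{conv}
\Lambda_M\Pi_m'(Nf)\to(\Lambda_MN)f\qquad\text{locally uniformly in }M\in O,
\end{equation}
for every $N$ in a basis of $B$, and hence for every $N\in B$. Let $X$ consist of the functions that satisfy (a), and for which these series converge and \eqref{conv} holds for all $B$ and $O$.

Suppose that $F$ and $F'=RF$ belong to $X$. Write $R=N/M$ as in Lemma~\ref{countable}. Since $NF=MF'$, \eqref{conv} gives $(\Lambda_MN)F=(\Lambda_MM)F'=0$. By \eqref{kernel}, $F$ lies on $H_R$.
\end{proof}

We can now define the space that appears in Theorem~\ref{main}. If $\deg P=n$, $F\in X$ and $P$ divides $F$, put
\begin{equation}\label{defW}
\W(P,F)=\{Q\in\Pn:\ Q/P\in\A\text{ and }F\text{ lies on }H_{Q/P}\}.
\end{equation}
This is a linear space, in which $P$ is regular. By \eqref{PHW}, it is the largest space $W\subset\Pn$ in which $P$ is regular and for which $F$ lies on $PH^W$. The next lemma shows that it depends essentially only on $F/P$ and $\A P$.

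\begin{lemma}\label{WX}
Let $\deg P=n$ and let $H'\subset H(P)$ be closed and of finite codimension. For $\gamma_{H'}$-almost every $F$,
\[
\W(P,F)=\{Q\in\A P\cap\Pn:\ QF/P\in X\}.
\]
\end{lemma}
\begin{proof}
We have $F\in X$ by Lemma~\ref{gauss}(b), so the right hand side is contained in the left by Lemma~\ref{carrier}(b). For the converse let $H''$ be the intersection of $H'$ with all the spaces $H_{Q/P}$, $Q\in\A P\cap\Pn$. It has finite codimension, since a basis of such $Q$ suffices. Write $F=F''+y$, where $F''$ has law $\gamma_{H''}$ and $y$ belongs to the finite dimensional space $H'\ominus H''$. Almost surely $F''$ lies on $H''$. Moreover $QF''/P\in X$ for all $Q\in\A P\cap\Pn$, by Lemma~\ref{gauss}(b) applied to the spaces $(Q/P)H''\subset H$ for $Q$ in a basis. If $F$ lies on $H_{Q/P}$ then so does $y$. Hence $Qy/P\in H\subset X$, and $QF/P\in X$.
\end{proof}

\begin{lemma}\label{simple}
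Let $\theta=(W,[P])\in\Theta$ with $\deg P=n$. Let $F\in X$ be divisible by $P$, and suppose that $F/P$ does not vanish at any zero of $P$. If $W=\C P$ or $W=\W(P,F)$, then $\theta$ is a simple zero of $F$.
\end{lemma}
\begin{proof}
In both cases $F$ lies on $H_\theta$. Let $\theta(t)=(W(t),[P(t)])$ be a holomorphic curve in $\Theta$ through $\theta$, with $P(t)$ monic of degree $n$. Write $\Lambda_t=\Lambda_{\theta(t)}$, and let a dot denote the derivative at $t=0$. We assume that $\Lambda_tF=O(t^2)$, and must show that $\dot\theta=0$.

The map $v\mapsto v\bmod P(t)$ vanishes on $H_{\theta(t)}$, so it is the product of $\Lambda_t$ and a holomorphic matrix. By Lemma~\ref{carrier}(a), the remainder of $F$ modulo $P(t)$ is therefore $O(t^2)$. On the other hand $F\equiv(P-P(t))F/P$ modulo $P(t)$. Hence $P$ divides $\dot PF/P$. Since $F/P$ does not vanish at the zeroes of $P$ and $\deg\dot P<n$, we get $\dot P=0$. This settles the case $W=\C P$.

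Suppose that $W=\W(P,F)$. Let $Q(t)\in W(t)$ be any holomorphic curve, with $Q=Q(0)$. It is enough to prove that $\dot Q\in W$. Take $v\in H_\theta\cap\ker\dot\Lambda$. Write $v=PJ_Wx$ and put $u(t)=J_{W(t)}x$, $u=u(0)$. Differentiating $\Lambda_t(P(t)u(t))=0$ and using $\dot P=0$, we find that $\Lambda_0(P\dot u)=-\dot\Lambda v=0$. So $P\dot u\in H_\theta$, that is, $\dot u\in H^W$. Since $Q(t)u(t)$ is holomorphic with values in $H$,
\[
\frac{\dot Q}{P}\,v=\dot Qu=\frac{d}{dt}\Big|_{t=0}\big(Q(t)u(t)\big)-Q\dot u\in H.
\]
Thus $H_{\dot Q/P}\supset H_\theta\cap\ker\dot\Lambda$, and in particular $\dot Q/P\in\A$. Now $F$ lies on $H_\theta$, and it lies on $\ker\dot\Lambda$ because $\dot\Lambda F=0$. So $F$ lies on $H_{\dot Q/P}$, and $\dot Q\in\W(P,F)=W$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{secmain}

From now on $P$ is again the polynomial of inside zeroes, unless it is a variable of integration, and $u=f/P$. Since $u$ has no zeroes in $U$, Lemma~\ref{simple} shows that $(\C P,[P])$ is almost surely a simple zero of $f$ in one of the manifolds $\Theta$. Lemma~\ref{kacrice} then gives
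\begin{equation}\label{palm}
\operatorname{Law}(f\mid P)\ll\gamma_{H(P)}\qquad\text{almost surely.}
\end{equation}

Let $f'$ be a copy of $f$ that has the same zeroes outside $U$ and is conditionally independent of $f$ given these zeroes. We mark its attributes with a prime. A function of $f$ is rigid if and only if it almost surely takes the same value at $f$ and at $f'$. The key to rigidity is the following result.

\begin{prop}\label{resample}
Almost surely $\deg P'=\deg P$ and $f'=Rf$, where $R=cP'/P$ for a constant $c\neq0$. Moreover $R$ is an almost isometric unit of $\A$.
\end{prop}
\begin{proof}
The first sentence follows from Lemma~\ref{liouville} applied to $f'/f$. For the second we iterate the resampling. Let $P_0$ have the law of $P$. Given $P_0,\dots,P_i$, draw a pair $(f_i,f_i')$ from the law of $(f,f')$ conditioned on $P=P_i$, and let $P_{i+1}$ be the inside polynomial of $f_i'$. Then $(P_i)$ is a stationary Markov chain, each $(f_i,f_i')$ is distributed as $(f,f')$, and
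\begin{equation}\label{chain}
c_iP_{i+1}f_i=P_if_i'\qquad\text{for some constants }c_i\ne0.
\end{equation}

All the $P_i$ have the same degree, so their span $W_\infty$ is finite dimensional. The span of $P_1,P_2,\dots$ is contained in $W_\infty$ and has the same law. The two spans are therefore almost surely equal, and $W_\infty$ is invariant under the shift. An invariant function of a stationary Markov chain is a function of the present state: its conditional expectations given $P_0,\dots,P_i$ have the form $\varphi(P_i)$ and converge to it, and stationarity makes the error independent of $i$. Hence there is a measurable map $\varphi$ such that $W_\infty=\varphi(P_i)$ almost surely, for every $i$.

We now condition on $W_\infty=W$. For $f_i$ this is a condition on its own inside polynomial $P_i$, and for $f_i'$ it is a condition on $P_{i+1}$. By \eqref{palm}, the conditional laws of $f_i$ and $f'_i$ satisfy the hypothesis of Lemma~\ref{test}. We apply that lemma to \eqref{chain}, with $\mathcal T_1=\mathcal T_2=W$ and $Y=WH$. It shows that, almost surely, for all $i$,
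\begin{equation}\label{congruent}
|c_i|^2P_{i+1}P_{i+1}^*-P_iP_i^*\quad\text{is Hilbert--Schmidt on }Y.
\end{equation}
Some finitely many of the $P_i$ form a basis of $W$. For these the operator $\sum P_iP_i^*$ is invertible, because $Y=\sum P_iH$. By \eqref{congruent} it is a compact perturbation of a positive multiple of $P_0P_0^*$. So $P_0:H\to Y$ has range of finite codimension, and being injective it is Fredholm. The same holds for $Q=c_0P_1$.

Let $R=Q/P_0$. Then $H_R=\{v:Qv\in P_0H\}$ has finite codimension, and likewise $H_{1/R}$. So $R$ is a unit of $\A$. Let $P_0^\dagger$ be a bounded left inverse of $P_0$, and put $T=P_0^\dagger Q$. This is a Fredholm operator on $H$ that acts as $R$ on $H_R$. By \eqref{congruent},
\[
TT^*-I=P_0^\dagger(QQ^*-P_0P_0^*)(P_0^\dagger)^*
\]
is Hilbert--Schmidt. Since $T$ is Fredholm, so is $T^*T-I$ a Hilbert--Schmidt operator. Thus $R$ is almost isometric.
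\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{resample}, $n$ is rigid and $u'=cu$. So the line $[u]=\C u$ is rigid. Conversely $[u]$ determines the outside zeroes, and we may condition on $[u]$ instead of on them. We fix the value of $n$ and define the space $W$ of the theorem to be $\W=\W(P,f)$. It contains $P$ as a regular element.

(a) By \eqref{palm} and Lemma~\ref{WX},
\[
\W=\{Q\in\A P\cap\Pn:Qu\in X\}\qquad\text{almost surely.}
\]
Since $P'/P$ is a unit we have $\A P'=\A P$, and so $\W'=\W$. Thus $\W$ is rigid.

For an admissible $W$ and $Q\in W$, let $\Phi_W(Q)$ be the class of the form $\|Q\,\cdot\,\|^2$ on $H^W$ modulo Hilbert--Schmidt forms. This is a Hermitian quadratic map from $W$ to a finite dimensional real vector space, and $V$ is the fibre of $\Phi_\W$ through $P$. The function $cP'/P$ is almost isometric and $cP'\in\W$. Restricting its form to $PH^\W$, we get $|c|^2\Phi_\W(P')=\Phi_\W(P)$. Hence $V=|c|V'$, which proves (a). Equivalently, the ray $\tau=\R_+\Phi_\W(P)$ is rigid.

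(b) We first find the joint law of $\W$, $P$ and $f$. Assign each admissible space to the first manifold $\Gamma$ of Lemma~\ref{strata} that contains it. Fix $\Gamma$, and let $s$ be the dimension of $\Theta=\Theta(\Gamma)$. Let $\mathcal S\subset\Theta\times X$ be the set of pairs $((W,[P]),F)$ such that
\begin{enumerate}
\item[(i)] $W$ is assigned to $\Gamma$, $\deg P=n$ and $\Z(P)\subset U$;
\item[(ii)] $F/P$ is entire and has no zeroes in $U$, and $\W(P,F)=W$.
\end{enumerate}
For a given $F$ there is at most one such pair, and its $P$ is the inside polynomial of $F$. By Lemma~\ref{simple}, every pair in $\mathcal S$ is a simple zero. Consequently, on the event that $\W$ is assigned to $\Gamma$, the law of $((\W,[P]),f)$ is the restriction to $\mathcal S$ of the measure $\mathbf M$. By Lemma~\ref{kacrice} it is equivalent to
\begin{equation}\label{joint}
\mathbf 1_{\mathcal S}(\theta,F)\,\mathbf 1_{\{k(\theta)=s\}}\,d\theta\,\gamma_{H_\theta}(dF).
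\end{equation}
By Lemma~\ref{WX}, condition (ii) agrees almost everywhere with a condition on $W$ and $[F/P]$ alone. Namely, it agrees with $\chi(W,[F/P])=1$, where $\chi(W,[u])$ is the indicator of
\[
u\text{ has no zeroes in }U\quad\text{and}\quad\{Q\in W^\sharp:Qu\in X\}=W.
\]

Under $\gamma_{H_\theta}$, the function $F/P$ is the Gaussian function of the space $H^W$ with norm $\|P\,\cdot\,\|$. Let $\hat\gamma_P$ be the law of $[F/P]$, which depends only on $W$ and $[P]$. Disintegrating \eqref{joint} over $\Gamma$, we see that for almost every value $W$ of $\W$ the law of $([P],[u])$ given $\W=W$ is equivalent to
\begin{equation}\label{givenW}
\mathbf 1_{\mathcal U}([P])\,\chi(W,[u])\,d[P]\,\hat\gamma_P(d[u]).
\end{equation}
Here $d[P]$ is a smooth volume on the projective space of $W$, and
\[
\mathcal U=\{[Q]:Q\in W,\ \deg Q=n,\ \Z(Q)\subset U,\ \codim QH^W=s\}.
\]
In particular $\codim PH^W=s$ almost surely.

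Next we disintegrate $d[P]$ along the ray $\tau$. Let $r$ be the generic rank of the real polynomial map $\Phi_W$, and let $d=\dim_\R W-r$. The image of $\Phi_W$ is a semi-algebraic set of dimension $r$, and the $r$-dimensional Jacobian of $\Phi_W$ is positive almost everywhere. By the coarea formula \cite[Theorem 3.2.22]{Fed}, the fibre through almost every point of $W$ has dimension $d$, and the conditional measures of Lebesgue measure on the fibres are equivalent to $d$-dimensional Hausdorff measure. Fibres over the same ray are dilates of one another. So the conditional probability $m_\tau$ of $d[P]$ given $\tau$ is equivalent to the projective image of the Hausdorff measure on any one of them, for almost every $\tau$.

If $P_1$ and $P_2$ are regular and have the same ray, we may rescale them so that $\Phi_W(P_1)=\Phi_W(P_2)$. Lemma~\ref{gauss}(a) then shows that $\hat\gamma_{P_1}$ and $\hat\gamma_{P_2}$ are equivalent. Hence, for $[P]\in\mathcal U$ with ray $\tau$, the measure $\hat\gamma_P$ is equivalent to $\bar\gamma_\tau=\int_{\mathcal U}\hat\gamma_Q\,m_\tau(d[Q])$. By \eqref{givenW}, the law of $([P],[u])$ given $\W=W$ and $\tau$ is equivalent to the product measure
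\[
\big(\mathbf 1_{\mathcal U}\,m_\tau\big)\otimes\big(\chi(W,\cdot)\,\bar\gamma_\tau\big).
\]
So the law of $[P]$ given $\W$, $\tau$ and $[u]$ is equivalent to $\mathbf 1_{\mathcal U}\,m_\tau$. By (a), both $\W$ and $\tau$ are functions of $[u]$. This is therefore the conditional law, and (b) follows.
\end{proof}

\begin{rem}
Taking $U$ empty, we see that every Gaussian entire function is determined by its zeroes up to a constant factor.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{division}]
Let $Q_0$ have degree $n$. Partial fractions and the division property show that $H_{Q/Q_0}\supset H(Q_0)$ for every $Q\in\Pn$. Hence $\W(P,f)=\Pn$, and $Q_0H^{\Pn}=H(Q_0)$ by \eqref{PHW}. For every polynomial $Q\neq0$ and every $\lambda$, dividing a non-zero element of $H(Q)$ by a suitable power of $z-\lambda$ gives an element of $H(Q)\setminus H((z-\lambda)Q)$. So $H(Q_0)$ has codimension exactly $n$, and the condition on codimensions in Theorem~\ref{main} holds automatically.
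\end{proof}

\section{Proof of Theorems~\ref{fock} and \ref{doubling}}\label{secfock}

Since $\nu$ is locally finite, the space $\mathcal F^2_\nu$ has the division property. By Corollary~\ref{division}, we need only decide which functions $R=Q/P$, $Q\in\Pn$, are almost isometric. We shall see that they satisfy $|R(\infty)|=1$. The set $V$ is then the product of the unit circle and a set of monic polynomials, and the circle factor does not affect the zeroes.

We use the following observation.

\begin{lemma}\label{trace}
Let $S$ be a compact operator, and suppose that $S^*S-SS^*=A_+-A_-$ with $A_\pm\ge0$. Then $\tr A_+\le\tr A_-$.
\end{lemma}
\begin{proof}
The operators $SS^*$ and $S^*S$ have the same positive eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$, which we continue by zeroes if there are finitely many. Let $p$ be the orthogonal projection onto the span of the first $N$ eigenvectors of $SS^*$ with positive eigenvalue and of $l$ orthonormal vectors in $\ker S^*$. By Ky Fan's inequality,
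\[
\tr(pA_+p)-\tr A_-\le\tr(pS^*Sp)-\tr(pSS^*p)\le\lambda_{N+1}+\dots+\lambda_{N+l}.
\]
Let $N\to\infty$, and then let the $l$ vectors exhaust a basis of $\ker S^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fock}]
Let $\Pi$ be the orthogonal projection of $L^2(\nu)$ onto $H$. For a bounded function $\psi$ we have $\|\psi\Pi\|_\HS^2=\int|\psi|^2d\sigma$. So $\psi\Pi$ is Hilbert--Schmidt if $\psi$ has bounded support, and compact if $\psi\to0$ at infinity.

Choose $r$ so that the finite zeroes and poles of $R$ lie in $\{|z|<r/2\}$. Let $\tilde R=R$ on $\{|z|>r\}$ and $\tilde R=1$ elsewhere, and put $h=|\tilde R|^2-1$. For $v\in H(P)$,
\[
\|Rv\|^2-\|v\|^2=\int h|v|^2d\nu+\int_{|z|\le r}\big(|Rv|^2-|v|^2\big)d\nu,
\]
and the last form is of trace class. Thus $R$ is almost isometric if and only if $\Pi h\Pi$ is Hilbert--Schmidt. As $\Pi h\Pi-h(\infty)\Pi$ is compact, this forces $|R(\infty)|=1$, and we may assume that $R(\infty)=1$. Then $|h|\simeq|\log|R||$ on $\{|z|>r\}$, and
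\[
\int h^2d\sigma=\|\Pi h\Pi\|_\HS^2+\|(I-\Pi)h\Pi\|_\HS^2.
\]
It remains to show that the last term is always finite.

Put $\psi=\tilde R-1$. For $v\in H(P)$ we have $Rv\in H$, and the map $v\mapsto\tilde Rv-Rv=\mathbf 1_{\{|z|\le r\}}(v-Rv)$ is Hilbert--Schmidt. So $(I-\Pi)\psi\Pi=(I-\Pi)\tilde R\Pi$ is Hilbert--Schmidt. The operator $S=\Pi\psi\Pi$ is compact and satisfies
\[
S^*S-SS^*=\Pi\psi(I-\Pi)\bar\psi\Pi-\Pi\bar\psi(I-\Pi)\psi\Pi.
\]
By Lemma~\ref{trace}, $(I-\Pi)\bar\psi\Pi$ is Hilbert--Schmidt as well. Finally
\[
(I-\Pi)h\Pi=\big((I-\Pi)\bar\psi\Pi\big)\tilde R\Pi+(I-\Pi)\overline{\tilde R}\big((I-\Pi)\psi\Pi\big),
\]
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{doubling}]
Replacing $\mu$ by $L\mu$ does not change $\kappa$, so we take $L=1$ and write $\rho=\rho_1$ and $d\nu=e^{-2\phi}\rho^{-2}dm$. We use the following facts from \cite[Section 2]{BMO}, see also \cite{MMO}. For both constructions, $H$ is the space $\mathcal F^2_\nu$ with an equivalent norm, and $K(z,z)\simeq e^{2\phi(z)}$. The function $\rho$ is $1$-Lipschitz and $\rho(z)=o(|z|)$ at infinity. Every entire function $v$ satisfies
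\begin{equation}\label{submean}
|v(z)|^2e^{-2\phi(z)}\lesssim\int_{D(z,\rho(z)/2)}|v|^2d\nu.
\end{equation}

Choose a maximal family of disjoint discs $D(z_j,\rho(z_j)/10)$. The discs $D_j=D(z_j,\rho(z_j)/2)$ cover the plane with bounded overlap, and $\mu(D_j)\simeq1\simeq\int_{D_j}\rho^{-2}dm$. So $(1+|z|)^{-2k}$ is integrable for $\rho^{-2}dm$ if and only if $k\ge\kappa$. By \eqref{submean}, the normalised reproducing kernels $k_j$ of $H$ at the points $z_j$ satisfy
\begin{equation}\label{bessel}
\sum_j|\langle v,k_j\rangle|^2\lesssim\|v\|^2\qquad(v\in H).
\end{equation}
In particular $H$ is infinite dimensional. We claim that $R=Q/P$ is almost isometric if and only if $R=c+O(z^{-\kappa})$ at infinity with $|c|=1$. For monic $Q$ of degree $n$ this says that $p_k(Q)=p_k(P)$ for $1\le k<\kappa$, so the claim implies the theorem.

Suppose that $R=1+O(z^{-\kappa})$. Then $\int_{|z|>r}|R-1|^2K(z,z)\,d\nu<\infty$ for large $r$. As in the previous proof, the region $\{|z|\le r\}$ makes a Hilbert--Schmidt contribution. So $v\mapsto(R-1)v$ is a Hilbert--Schmidt operator from $H(P)$ to $H$, for either norm, and $R$ is almost isometric.

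Conversely, suppose that $R$ is almost isometric. Let $p$ be the orthogonal projection onto $H_R$, and let $T=T_R$. Then $T^*T-I$ is Hilbert--Schmidt. The range of $T$ has finite codimension. Indeed, $T$ has closed range and finite dimensional kernel, while $T-R(\infty)$ is compact, as one sees in the norm of $L^2(\nu)$. Hence $|R(\infty)|=1$, $T$ is Fredholm, and $G=TT^*-I$ is Hilbert--Schmidt. For all but finitely many $j$ we have $T^*k_j=\overline{R(z_j)}\,pk_j$, and so
\[
\langle Gk_j,k_j\rangle=|R(z_j)|^2-1-|R(z_j)|^2\|(I-p)k_j\|^2.
\]
By \eqref{bessel}, both $\sum\|Gk_j\|^2$ and $\sum\|(I-p)k_j\|^2$ are finite. Omitting finitely many terms, we obtain
\begin{equation}\label{sum}
\sum_j\big(|R(z_j)|^2-1\big)^2<\infty.
\end{equation}
We may assume that $R=1+bz^{-k}+O(z^{-k-1})$ with $b\ne0$ and $k\ge1$. There is an open sector in which $|R(z)|^2-1\gtrsim|z|^{-k}$ for large $z$. For $t=2^i$ let $\Delta_t$ be the disc of radius $\varepsilon t$ centred on the bisector at distance $t$ from the origin. For small fixed $\varepsilon$ the doubled discs $2\Delta_t$ are disjoint and lie in the sector. When $t$ is large, every $D_j$ that meets $\Delta_t$ has its centre in $2\Delta_t$. Using the doubling condition,
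\[
\#\{j:z_j\in2\Delta_t\}\gtrsim\mu(\Delta_t)\gtrsim\mu(D(0,2t)).
\]
Now \eqref{sum} gives $\sum_i2^{-2ki}\mu(D(0,2^{i+1}))<\infty$, which means that $k\ge\kappa$.
\end{proof}

\section*{Appendix: Two families of examples}

\subsection*{Cauchy sums}
Let $t_j\to\infty$ be distinct points, and let $w_j>0$ satisfy $\sum w_j^2/(1+|t_j|^2)<\infty$. Let $A$ be an entire function with simple zeroes at the $t_j$ and no others, and consider
\[
f(z)=A(z)\sum_j\frac{a_jw_j}{z-t_j}.
\]
The space $H$ consists of the same sums with $(a_j)$ replaced by a sequence $(c_j)\in\ell^2$. It is a Cauchy--de Branges space \cite{ABB}, and partial fractions show that it has the division property. Since $v(t_j)=A'(t_j)w_jc_j$, the form $\|Rv\|^2-\|v\|^2$ differs by finite rank from $\sum(|R(t_j)|^2-1)|c_j|^2$, where we omit the poles of $R$. So $R=Q/P$ is almost isometric if and only if $\sum(|R(t_j)|^2-1)^2<\infty$.

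Suppose that the $t_j$ are real. For monic $Q$ of degree $n$ and large real $t$,
\[
\log|R(t)|=-\sum_{k\ge1}\frac{\re\big(p_k(Q)-p_k(P)\big)}{kt^k}.
\]
Let $\kappa$ be the least $k$ with $\sum(1+|t_j|)^{-2k}<\infty$. If $\kappa$ is finite, Corollary~\ref{division} shows that $n$ and $\re p_1,\dots,\re p_{\kappa-1}$ are rigid, and that the process is tolerant subject to these. If there is no such $k$, the condition becomes $|Q|=|P|$ on $\R$. The conditional law is then carried by the configurations in $U$ obtained by reflecting some of the inside zeroes in the real axis, and each of them has positive conditional probability.

\subsection*{A linear constraint}
Let $H$ be the subspace of the Bargmann--Fock space defined by $v(0)+v(1)+v(2)=0$. Almost surely $P$ does not vanish at $0$, $1$ or $2$, and \eqref{defW} gives
\[
W=\{Q\in\Pn:Q(0)u(0)+Q(1)u(1)+Q(2)u(2)=0\},\qquad u=f/P.
\]
For $n\ge1$ this is a hyperplane, whose coefficients are read off from the outside zeroes. So the linear equations in Theorem~\ref{main} do occur.

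\end{document}
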